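\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\U}{U}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Flux groups of symplectic $4$-manifolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the flux group of a closed symplectic $4$-manifold of general type is trivial, with no assumption on its fundamental group or on the class of its symplectic form. More generally, on a closed symplectic $4$-manifold of Kodaira dimension different from one, every loop of symplectomorphisms with contractible orbits is homotopic to a Hamiltonian loop. After blowing down exceptional spheres of minimal area, both results follow from the study of a secondary operation on Floer--Novikov cohomology, which vanishes for every value of the flux but would acquire a pole at a non-Hamiltonian loop.
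\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $(M,\om)$ be a closed connected symplectic manifold, and let $\phi=\{\phi_t\}$ be a loop of symplectomorphisms based at the identity. Under $\phi$, each closed curve $\gamma$ in $M$ sweeps out a torus $(s,t)\mapsto\phi_t(\gamma(s))$. The symplectic areas of these tori define a class in $H^1(M;\R)$, the \emph{flux} of $\phi$, which vanishes exactly when $\phi$ is homotopic to a Hamiltonian loop. The fluxes of all loops form the \emph{flux group} $\Gamma_\om$, and
\[
\Symp_0(M,\om)/\Ham(M,\om)\cong H^1(M;\R)/\Gamma_\om .
\]
Ono~\cite{On} proved that $\Gamma_\om$ is always discrete. It is natural to ask when it is zero.

The basic examples of loops with nonzero flux are the translations of a torus, whose orbits $t\mapsto\phi_t(p)$ are essential. Lalonde, McDuff and Polterovich~\cite{LMP1} raised the question whether a loop with contractible orbits must have zero flux. Whenever this holds, $\Gamma_\om$ embeds in the center of $\pi_1(M)$, and it vanishes if $\chi(M)\neq0$, see~\cite{At}. As they pointed out, the answer is negative in dimension six, where McDuff~\cite{MD:Moment} had found a non-Hamiltonian circle action with fixed points. Tolman~\cite{To} later found one with isolated fixed points. In dimension four the answer is positive for circle actions~\cite{MD:Moment,LMP1}, but the proofs use the structure of the action and do not apply to arbitrary loops.

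For arbitrary loops, the known results impose a condition on the class $[\om]$. The flux group vanishes if $[\om]$ is a multiple of $c_1$ (McDuff~\cite{MD:Flux}), or if $M$ has the hard Lefschetz property and a nonzero characteristic number (K\k{e}dra--Kotschick--Morita~\cite{KKM}). Loops with contractible orbits have zero flux if multiplication by $[\om]^{n-1}$ is injective on $H^1(M^{2n};\R)$~\cite{LMP1}, or if $[\om]$ is a multiple of $c_1$ on $\pi_2(M)$ (Atallah~\cite{At}). In dimension four these conditions leave out a great deal. Every finitely presented group is the fundamental group of a symplectic $4$-manifold of general type~\cite{Go}, the Lefschetz condition fails whenever $b_1$ is odd, and proportionality to $c_1$ is usually destroyed by a small perturbation of $\om$. Our first result requires no such condition.

\begin{thm}\label{GeneralType}
Let $(M,\om)$ be a closed symplectic $4$-manifold of general type, that is, of Kodaira dimension two. Then $\Gamma_\om=0$.
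\end{thm}

Consequently, the inclusion of $\Ham(M,\om)$ in $\Symp_0(M,\om)$ is a weak homotopy equivalence, and every symplectic fibration with fiber $M$ over a simply connected base is Hamiltonian. The same methods answer the question of~\cite{LMP1} for three of the four Kodaira dimensions, namely,

\begin{thm}\label{Contractible}
Let $(M,\om)$ be a closed symplectic $4$-manifold whose Kodaira dimension is not one. Then every loop of symplectomorphisms with contractible orbits is homotopic to a Hamiltonian loop.
\end{thm}

A lemma of Pinsonnault~\cite{Pi} on exceptional spheres of minimal area allows us to blow down a loop without changing its flux. The main point is then the following statement.

\begin{prop}\label{Main}
Let $(M,\om)$ be a minimal closed symplectic $4$-manifold which is neither rational nor ruled. If it carries a loop of symplectomorphisms with contractible orbits and nonzero flux, then $c_1^2(M)=0$.
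\end{prop}

Here is the idea of the proof. If $a$ is the flux of the loop, we consider the Floer--Novikov complexes of isotopies of flux $\lambda a$, $0\leq\lambda\leq1$, with coefficients twisted by a variable $z$ which records the periods of $a$. As in the work of L\^e and Ono~\cite{LO,On}, properties that hold for generic $z$ do not depend on $\lambda$. The ranks of the cohomology groups give no contradiction, so we follow instead the operator which $c_1$ induces on circle-equivariant cohomology. This is a form of the connection studied by Givental~\cite{Gi} and Seidel~\cite{Se:Connections}. In degree two it vanishes at $\lambda=0$, hence also at $\lambda=1$. But at $\lambda=1$ the loop singles out a special value of $z$, and if $c_1^2\neq0$ the operator has a pole there. To exhibit this pole we need to know that $[\om]$ and $c_1$ survive the twisting of the coefficients. We deduce this from McDuff's results~\cite{MD:Fibrations} on Hamiltonian fibrations over $S^2$.

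The argument does not settle the case of Kodaira dimension one, where the minimal model has $c_1^2=0$. We do not know whether Theorem~\ref{Contractible} holds there.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Loops and exceptional spheres}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we reduce the study of loops to the case of manifolds without holomorphic spheres. We use the theory of $J$-holomorphic curves as presented in~\cite{MS:Book}. Cohomology has real coefficients unless otherwise stated, and blow-ups of rational or ruled manifolds are again called rational or ruled.

\subsection{Minimal manifolds}

Rational and ruled manifolds have Kodaira dimension $-\infty$. Any other closed symplectic $4$-manifold has a minimal model satisfying $c_1^2\geq0$ and $c_1\cdot[\om]\leq0$, by the work of Taubes~\cite{Ta} and Liu~\cite{Liu}. Its Kodaira dimension is $2$ if $c_1^2>0$, it is $0$ if $c_1$ is torsion, and it is $1$ otherwise. The next fact is well known.

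\begin{lemma}\label{NoSpheres}
A minimal symplectic $4$-manifold which is neither rational nor ruled admits a compatible almost complex structure $J$ with no nonconstant $J$-holomorphic sphere.
\end{lemma}

\begin{proof}
For generic $J$, every simple $J$-sphere has $c_1\geq1$. By the adjunction inequality, it is either exceptional or has nonnegative self-intersection. The first case contradicts minimality. In the second case, smoothing its singularities gives an embedded symplectic surface with $c_1\geq1$ and nonnegative self-intersection. Such a surface exists only in rational or ruled manifolds, see~\cite{Liu,MS:Survey}.
\end{proof}

\subsection{Blowing down a loop}

We will use the following result.

\begin{lemma}[Pinsonnault~\cite{Pi}, Lemma 1.2]\label{MinimalArea}
In a closed symplectic $4$-manifold not diffeomorphic to $\CP^2\#\overline{\CP}{}^2$, an exceptional class of minimal area has an embedded $J$-holomorphic representative for every tame $J$.
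\end{lemma}

\begin{prop}\label{BlowDown}
Suppose that $(M,\om)$ is not minimal, rational, or ruled, and let $\phi$ be a loop of symplectomorphisms of $M$. Then the minimal model $M_0$ carries a loop with contractible orbits which has the same flux as $\phi$ in $H^1(M_0)=H^1(M)$.
\end{prop}

\begin{proof}
Let $\Sigma$ be an exceptional sphere of minimal area. By Lemma~\ref{MinimalArea}, its class has an embedded holomorphic representative for every $J$. Under this hypothesis, Lalonde and Pinsonnault~\cite[\S2]{LP} show that the group of symplectomorphisms preserving $[\Sigma]$ is weakly equivalent to the subgroup of those which act through $\U(2)$ on a standard neighborhood of $\Sigma$, see also~\cite[\S4]{Pi}. We can therefore assume that $\phi$ lies in this subgroup. It then descends to a loop on the blow-down which acts linearly on the inserted ball. The center of the ball is fixed, so all orbits are contractible. Every class in $H_1(M)$ is represented by a curve outside the invariant neighborhood, and the torus it sweeps out is unaffected by the blow-down. Hence the flux is unchanged. We conclude by induction on $b_2$.
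\end{proof}

\begin{defn}
A triple $(M,\om,\phi)$ is \emph{normalized} if $M$ is minimal and neither rational nor ruled, $[\om]$ is integral, the loop $\phi$ has contractible orbits and flux $a\neq0$, and the closed $1$-forms generating $\phi$ lie in the class $a$ at each time.
\end{defn}

Note that $a$ is then an integral class. Any loop as in Proposition~\ref{Main} gives rise to a normalized triple with the same $M$ and the same $c_1$. Indeed, let $\om'$ be a rational form close to $\om$. By Moser's argument, $\phi$ is homotopic through loops of diffeomorphisms to a loop preserving $\om'$, see~\cite{LMP2}. Some swept torus still has nonzero area, and the conditions on $M$ are invariant under deformation. We then rescale $\om'$, and achieve the last condition by a homotopy of the loop, as in the deformation lemma of~\cite{LO}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
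\section{Cohomology twisted by the flux}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we fix a normalized triple $(M,\om,\phi)$. Let $\R[[\eps]]_{\pm}$ be the local system on $M$ with fiber $\R[[\eps]]$ and holonomy $e^{\pm\eps a}$. Our goal is to prove

\begin{prop}\label{Lifts}
For either sign, the classes $[\om]$ and $c_1$ lie in the image of the reduction map $H^2(M;\R[[\eps]]_\pm)\to H^2(M)$.
\end{prop}

The substitution $\eps\mapsto-\eps$ exchanges the two signs, so it is enough to treat one of them.

\subsection{Products in Hamiltonian fibrations}

Let $E\to S^2$ be a Hamiltonian fibration with closed fiber $F$, and suppose that $F$ has a compatible almost complex structure without nonconstant spheres. Write $i_!:H^*(F)\to H^{*+2}(E)$ for the push-forward, and put $x=i_!1$. Let $\circ$ be the part of the quantum product of $E$ coming from classes in the fiber. Let $\langle\cdots\rangle$ denote the genus zero Gromov--Witten invariants of $E$ in section classes, summed over the Novikov ring. Since the Gromov--Witten invariants of $F$ in nonzero classes vanish, Theorems 1.1 and 1.5 and Proposition 1.6 of McDuff~\cite{MD:Fibrations} give the following facts, for $A\in H^*(E)$ and $b,c\in H^*(F)$.
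\begin{enumerate}
\item[(a)] Restriction to $F$ is surjective, and $i_!$ is injective.
\item[(b)] $\langle i_!b,i_!c,x\rangle=\int_FS\,b\,c$, where the Seidel element $S$ is even and invertible for the cup product.
\item[(c)] $A\circ i_!c=i_!(A|_F\,c)$, and restriction to $F$ takes $\circ$ to the cup product.
\item[(d)] $\langle A,i_!b,i_!c\rangle=0$ whenever $bc=0$.
\end{enumerate}
The next lemma is a variant of the ring splitting theorem~\cite[Theorem 1.2]{MD:Fibrations}, which has a hypothesis on the invariants of $E$ rather than on those of $F$.

\begin{lemma}\label{Ideal}
Let $A,B\in H^*(E)$ be homogeneous classes with $AB=i_!b_0$. Then $b_0$ lies in the ideal of $H^*(F)$ generated by $A|_F$ and $B|_F$.
\end{lemma}

\begin{proof}
By (c) we have $A\circ B=i_!b$, where $b$ is the sum of $b_0$ and of terms of positive area. Let $c$ be a class with Novikov coefficients which is annihilated by $A|_F$ and $B|_F$. Apply the associativity of the quantum product of $E$ to $A$, $B$, $i_!c$, $x$, and keep the terms in section classes. This gives
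\[
\langle A\circ B,i_!c,x\rangle+\langle A,B,i_!c\circ x\rangle
=\pm\big(\langle A\circ i_!c,B,x\rangle+\langle A,i_!c,B\circ x\rangle\big).
\]
By (c), $i_!c\circ x=0$, $A\circ i_!c=0$, and $B\circ x=i_!(B|_F)$. The last term therefore vanishes by (d), and (b) yields $\int_FSbc=0$. Replacing $c$ by $S^{-1}c$, we get $\int_Fbc=0$. For $c$ with real coefficients, the term of area zero is $\int_Fb_0c=0$. Thus $b_0$ is orthogonal to the annihilator of the ideal, and Poincar\'e duality shows that it belongs to the ideal.
\end{proof}

\subsection{The fibrations associated to the loop}

Let $P\to S^2$ be the fibration obtained by gluing two copies of $D^2\times M$ by the map $(t,p)\mapsto(t,\phi_t(p))$. This map pulls $\om$ back to $\om+dt\wedge(\alpha+dg_t)$, where $\alpha$ is a fixed closed form in the class $a$ and the $g_t$ are functions on $M$. Let $\rho(r)$ be a function on the first disc which is $0$ near the center and $1$ near the boundary. The forms
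\[
\om+\rho\,dt\wedge\alpha-d(\rho\,g_t\,dt)\qquad\text{and}\qquad\om
\]
on the two halves define a $2$-form $\Omega$ on $P$. Because the orbits are contractible, $\pi_1(P)=\pi_1(M)$, so that $\alpha$ extends from the first half to a closed $1$-form on $P$ with integral periods. We denote this extension by $a$. Setting $x=-d\rho\wedge dt$ and orienting $S^2$ so that $x$ has integral $1$, we have
\[
d\Omega=-a\wedge x .
\]
Let $Q\to S^3$ be the pull-back of $P$ by the Hopf map. The projection $\eta:Q\to P$ is a circle bundle, with a connection form $\nu$ coming from $S^3$ and satisfying $d\nu=x$. The form $\Omega_Q=\Omega-a\wedge\nu$ is closed and restricts to $\om$ on the fibers of $Q\to S^3$.

For $Y=M$, $P$ or $Q$, let $H^*_a(Y)$ be the cohomology of the algebra of polynomials in a variable $h$ of degree zero, with differential forms on $Y$ as coefficients, where $dh=a$. The derivation $N=\partial/\partial h$ is surjective on this algebra, and its kernel is the de Rham complex. We get an exact sequence
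\begin{equation}\label{LES}
\cdots\to H^k(Y)\to H^k_a(Y)\stackrel{N}{\to}H^k_a(Y)\to H^{k+1}(Y)\to\cdots
\end{equation}
in which the last map sends the image of $g\in H^k(Y)$ to $a\cup g$. We will not distinguish in the notation between ordinary classes and their images in $H^*_a$. The polynomials of degree less than $m$ compute the cohomology of a flat bundle $V_m$ pulled back from the circle, whose monodromy is the shift $h\mapsto h+1$. Thus $H_a^*(Y)$ is the direct limit of the groups $H^*(Y;V_m)$.

Since $a\neq0$, multiplication by $a$ maps $H^3(M)$ onto $H^4(M)$. By~\eqref{LES}, the locally nilpotent operator $N$ is then injective on $H^4_a(M)$, and we obtain
\begin{equation}\label{TopDegrees}
H^3_a(M)=H^3(M)+NH^3_a(M),\qquad H^4_a(M)=0 .
\end{equation}
Note also that $H^0_a(M)=\R$, since a shift-invariant polynomial is constant.

\begin{lemma}\label{ProductsInQ}
We have
\begin{enumerate}
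\item $H^3_a(Q)=H^3(Q)+NH^3_a(Q)$,
\item $H^2(Q)\cdot H^2_a(Q)=0$ in $H^4_a(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first realize twisted classes as ordinary ones. The shift preserves the lattice of integer-valued polynomials. Hence there is a flat torus bundle $Q'\to Q$ whose fibers have first cohomology $V_m\oplus V_m^*$ and carry a parallel symplectic form $\sigma$. Using forms invariant under fiberwise translations, we see that
\[
H^*(Q')=\bigoplus_{k,j}H^k\big(Q;\Lambda^j(V_m\oplus V_m^*)\big)
\]
as a bigraded ring. We call $j$ the weight. The same decomposition holds for the fiber $M'$ of $Q'\to S^3$. The closed form $\Omega_Q+\sigma$ is symplectic on $M'$. Moreover, $M'$ has a compatible almost complex structure without spheres: lift the structure of Lemma~\ref{NoSpheres} horizontally, so that every holomorphic sphere lies in a torus and is constant.

Let $E$ be the pull-back of $Q'$ by $S^2\times T^2\to S^2\times S^1\to S^3$, where the second map has degree one and collapses $\{\infty\}\times S^1$. After adding a large area form of $T^2$ to $\Omega_Q+\sigma$, the projection $E\to S^2$ becomes a Hamiltonian fibration with fiber $F=M'\times T^2$ over $\infty$. The pull-back map
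\begin{equation}\label{PullBack}
H^{*-3}(M')=H^*(Q',M')\longrightarrow H^*(E,F)=H^{*-2}(F)
\end{equation}
is $y\mapsto\pm ey$ for a nonzero class $e\in H^1(T^2)$, so it is injective. The connecting homomorphism of $(E,F)$ vanishes by (a), and therefore so does that of $(Q',M')$. Looking at weights $0$ and $1$, we conclude that $H^*(Q)\to H^*(M)$ and $H^*_a(Q)\to H^*_a(M)$ are onto. In degree $3$, the kernel of the second map is spanned by the volume class of $S^3$, because $H^0_a(M)=\R$. Statement (1) now follows from~\eqref{TopDegrees}.

For (2), let $A\in H^2(Q)$ and $B\in H^2(Q;V_m)$. By~\eqref{TopDegrees}, we can increase $m$ so that $AB$ restricts to zero in $H^4(M;V_m)$. View $B$ as a class of degree $3$ and weight $1$ on $Q'$. Then $AB$ comes from a class $y\in H^5(Q',M')=H^2(M')$ of weight $1$. By~\eqref{PullBack} and Lemma~\ref{Ideal}, $ey$ lies in the ideal of $H^*(M')\otimes H^*(T^2)$ generated by $A|_{M'}$ and $B|_{M'}$. Hence $y$ lies in the ideal of $H^*(M')$ which these classes generate. In degree $2$, this ideal is spanned by $A|_{M'}$, which has weight $0$. Consequently, $y=0$.
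\end{proof}

\subsection{Proof of Proposition~\ref{Lifts}}

Write $H=H^2_a(P)$, and let $Z\subset H$ be the kernel of multiplication by $x$. The Gysin sequence
\[
H^3_a(Q)\stackrel{\eta_!}{\longrightarrow}H\stackrel{x}{\longrightarrow}H^4_a(P)\stackrel{\eta^*}{\longrightarrow}H^4_a(Q)
\]
commutes with $N$. By Lemma~\ref{ProductsInQ}(1), for every $m\geq1$,
\begin{equation}\label{Kernel}
Z=\eta_!H^3(Q)+N^mZ,\qquad NZ=N^mZ .
\end{equation}
The closed element $W=\Omega+hx$ satisfies $NW=x$, and $\eta^*W=\Omega_Q+d(h\nu)$ represents an ordinary class. Lemma~\ref{ProductsInQ}(2) thus gives
\begin{equation}\label{Divisible}
W\cdot H\subset xH,\qquad H^2(P)\cdot H\subset xH .
\end{equation}

We claim that $x\in N^mH$ for all $m$. This holds for $m=1$. Suppose that $x=N^mw$, and use~\eqref{Divisible} to write $Ww=xy$. Applying $N^m$ to this equation, we find
\[
N^my-W-mN^{m-1}w\in Z .
\]
Applying $N$ once more gives $N^{m+1}y-(m+1)x\in NZ=N^{m+1}Z$, which proves the claim.

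Now fix $m$ and write $x=N^mw$. For $\beta\in H^2(P)$, we have $\beta w=xy$ for some $y$, and applying $N^m$ shows that $\beta\in N^mH+Z$. The same is true of $W$. Indeed, if $x=N^{m+1}w'$, then $W-N^mw'$ is killed by $N$ and so comes from $H^2(P)$. The class $W$ restricts to $[\om]$ on $M$, and the vertical Chern class restricts to $c_1$. By~\eqref{Kernel}, both $[\om]$ and $c_1$ therefore lie in
\[
N^mH^2_a(M)+\big(\eta_!H^3(Q)\big)\big|_M .
\]
The classes in the second summand are Poincar\'e dual to elements of the kernel of $H_2(M)\to H_2(P)$. By the Wang sequence, this kernel is spanned by the tori swept out by $\phi$, whose classes are spherical because the orbits are contractible. The bundle $V_{m+1}$ is trivial over a sphere, so pushing forward its flat sections shows that the dual of a spherical class lies in $N^mH^2_a(M)$. We conclude that $[\om]$ and $c_1$ belong to $N^mH^2_a(M)$ for all $m$.

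Finally, let $\beta$ be a closed form representing one of these two classes. Since $N$ is surjective on cochains, we can write $\beta=N^mw$ exactly, with $w$ closed. Then $w$ has degree at most $m$ in $h$. Letting $\eps$ act as $N$ identifies $V_{m+1}$ with $\R[[\eps]]_\pm/\eps^{m+1}$ for one of the signs, and identifies $N^m:V_{m+1}\to\R$ with reduction modulo $\eps$. So $[\beta]$ lifts modulo every power of $\eps$. A finite free complex over $\R[[\eps]]$ is a sum of complexes of rank one and of complexes $\eps^k:\R[[\eps]]\to\R[[\eps]]$. It follows that $[\beta]$ lifts to $\R[[\eps]]_\pm$.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equivariant Floer--Novikov cohomology}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we prove Proposition~\ref{Main}. We keep the normalized triple $(M,\om,\phi)$ and the form $\alpha$, and we fix $J$ as in Lemma~\ref{NoSpheres}. Our Floer equations use this one almost complex structure, so that no bubbling occurs. We take for granted the usual analysis of Floer's equation: transversality is obtained by perturbing the Hamiltonian~\cite{FHS,LO}, and moduli spaces of bounded energy are compactified by broken solutions into coherently oriented topological manifolds with corners (see~\cite{BC} for the corners). Only spaces of dimension at most two are needed.

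\subsection{Floer data and energy}

Write $S^1=\R/\Z$. A family of closed $1$-forms $\vartheta_{s,t}$ determines vector fields by $\om(X_{s,t},\cdot)=\vartheta_{s,t}$, and hence the equation
\begin{equation}\label{Floer}
\partial_su+J\big(\partial_tu-X_{s,t}(u)\big)=0,\qquad u:\R\times S^1\to M .
\end{equation}
The energy of a solution is
\begin{equation}\label{Energy}
\En(u)=\int|\partial_su|^2\,ds\,dt=\int u^*\om+\int\vartheta_{s,t}(\partial_su)\,ds\,dt .
\end{equation}
We only consider solutions whose loops $u(s,\cdot)$ are contractible.

A \emph{Floer datum} $\dd$ of flux $\lambda\in\R$ consists of forms $\vartheta_t=\lambda\alpha+dH_t$, together with a \emph{rotation datum} $\vartheta^\tau_{s,t}=\lambda\alpha+dH^\tau_{s,t}$, $\tau\in S^1$, equal to $\vartheta_t$ for $s\leq-1$ and to $\vartheta_{t+\tau}$ for $s\geq1$. We require the contractible $1$-periodic orbits of $X_t$ to be nondegenerate. For two such orbits $\gamma_\pm$, let $\Mm(\gamma_-,\gamma_+)$ be the space of nonstationary solutions for $\vartheta_t$ with limits $\gamma_\pm$, modulo translation. Let $\Bb(\gamma_-,\gamma_+)$ be the space of pairs $(\tau,u)$, where $u$ is a solution for $\vartheta^\tau$ with limits $\gamma_-(t)$ and $\gamma_+(t+\tau)$. We require these spaces, and the part of $\Bb$ lying over $\tau=0$, to be regular. Such data exist for every $\lambda$.

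For each orbit $\gamma$, choose a capping disc and a path from a base point to $\gamma(0)$. Closing a cylinder $u$ with the discs defines integers $\om(u)$ and $c_1(u)$. Closing the path $u(\cdot,0)$ defines an integer $a(u)$. The following estimate goes back to L\^e and Ono~\cite{LO,On}.

\begin{lemma}\label{Estimate}
Given a datum $\dd$ of flux $\lambda$, there is a compact interval $I$ containing $\lambda$ in its interior with the following property. Let $\dd'$ be any datum of flux $\lambda'\in I$. Consider a $C^1$-bounded family of forms $\lambda(s)\alpha+dH_{s,t}$. Suppose that, outside a bounded number of $s$-intervals of bounded length, each member is locally independent of $s$ and is a rotate in $t$ of the forms $\vartheta_t$ of $\dd$ or of $\dd'$. Then the finite energy solutions of~\eqref{Floer} satisfy
\[
\om(u)+\lambda'a(u)\geq\tfrac14\En(u)-\mathrm{const}.
\]
\end{lemma}

\begin{proof}
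Choose $r>0$ and functions $k_t$ such that $\alpha_t=\alpha-dk_t$ vanishes on the ball of radius $r$ about $\gamma(t)$, for each contractible orbit $\gamma$ of $\dd$. By the Arzel\`a--Ascoli theorem, there is $\mu>0$ such that any contractible loop $\ell$ with $\|\dot\ell-X_t(\ell)\|_{L^2}<\mu$ is uniformly $r$-close to an orbit. So if $u$ solves the equation of $\dd$ near some value of $s$, then either $\alpha_t(\partial_su)=0$ for all $t$, or $\|\partial_su(s,\cdot)\|_{L^2}\geq\mu$. In both cases,
\[
\Big|\int_{S^1}\alpha_t(\partial_su)\,dt\Big|\leq C\,\|\partial_su(s,\cdot)\|^2_{L^2},\qquad C=\mu^{-1}\max|\alpha_t| .
\]
The constant $C$ depends only on $\dd$, and we set $I=\{\lambda':|\lambda'-\lambda|\leq1/(2C)\}$.

By~\eqref{Energy}, for a solution in the given family,
\[
\En(u)=\om(u)+\lambda'a(u)+\int(\lambda(s)-\lambda')\,\alpha(\partial_su)\,ds\,dt+O(1).
\]
The integrand vanishes where the equation is that of $\dd'$. The intervals where it is that of $\dd$ contribute at most $\frac12\En(u)+O(1)$, since $dk_t$ gives only boundary terms. The remaining intervals contribute $O(\En(u)^{1/2})$ by the Cauchy--Schwarz inequality. The lemma follows.
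\end{proof}

For a compact interval $I$, let $R_I$ be the ring of series $\sum c_{kl}\,q^kz^l$, with $k,l\in\Z$ and $c_{kl}\in\R$, which have only finitely many terms with $k+\lambda' l\leq C$ for each $\lambda'\in I$ and each $C$. We write $R_{\lambda'}$ when $I$ is a point. These rings are integral domains, and $R_I\subset R_{\lambda'}$ for $\lambda'\in I$.

\subsection{The operations}

Let $\dd$ and $I$ be as in Lemma~\ref{Estimate}. Let $C^*$ be the free $R_I[v^{\pm1}]$-module generated by the contractible orbits, with its cohomological Conley--Zehnder grading and with $\deg v=2$. Each $C^k$ has finite rank over $R_I$. In all operators below, a cylinder $u$ takes $\gamma_+$ to
\[
q^{\om(u)}z^{a(u)}v^{c_1(u)}\gamma_- ,
\]
and the sums converge in $R_I$ by Lemma~\ref{Estimate} and compactness. The zero-dimensional parts of $\Mm$ and $\Bb$ define the differential $d$ and an operator $\Delta$ of degree $-1$, with $d\Delta+\Delta d=0$. The \emph{equivariant complex} is
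\[
\mathbf C=C[\zeta]/\zeta^2,\qquad\mathbf d=d+\zeta\Delta,\qquad\deg\zeta=2 .
\]

We now describe the connection of~\cite{Se:Connections}, modulo $\zeta^2$, in terms of holonomy. Let $L$ be a Hermitian line bundle with connection whose Chern class is $c_1$. Fix a unitary trivialization of $L$ along each orbit $\gamma$ which extends over its capping disc, and regard $v^j\gamma$ as the same orbit with this trivialization twisted $j$ times at constant speed. For a cylinder $u$ between two such generators, parallel transport along $\R\times\{t\}$ is given by an angle $\theta_u(t)\in\R/\Z$. We choose the direction of twisting so that the map $\theta_u:S^1\to\R/\Z$ has degree zero when $u$ takes $v^j\gamma_+$ to $v^{j+c_1(u)}\gamma_-$. The mean of a real lift of $\theta_u$ then defines
\[
\theta(u)\in\R/\Z .
\]
This angle is additive under concatenation, and it does not change when $u$ is rotated together with the trivializations at its ends. By exponential decay, it extends continuously to the compactified moduli spaces, where its value on a broken solution is the sum of its values on the pieces.

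Define an operator $\kappa$ of degree $2$ on $\mathbf C$ in the same way as $\mathbf d$, except that instead of counting points we integrate $d\theta$ over the one-dimensional parts of $\Mm$ and $\Bb$. The integral of $d\theta$ over the boundary of a two-dimensional moduli space is zero. This boundary is made of products of a zero-dimensional and a one-dimensional space. By additivity, we obtain $\mathbf d\kappa=\kappa\mathbf d$.

The operator $\kappa$ is linear over $R_I[\zeta]$, but it does not commute with $v$. Twisting the trivializations at both ends once leaves $\theta$ unchanged on $\Mm$, and changes it by $\pm\tau$ on $\Bb$. Consequently,
\[
\kappa=\iota_c+\zeta\,(B_c+G\,v\partial_v),
\]
where $\iota_c$, $B_c$ and $G$ are $R_I[v^{\pm1}]$-linear, and $G$ is obtained by integrating $\pm d\tau$ over the one-dimensional part of $\Bb$. The function $\tau$ has a real lift which jumps by one at $\tau=0$. Counting the points of the zero-dimensional part of $\Bb$ with this lift as weight gives a chain homotopy between $\pm G$ and the count of solutions with $\tau=0$. The latter is a continuation map from $\dd$ to itself. Thus $G$ is a chain map homotopic to $\pm\mathrm{id}$.

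The same construction applies to a line bundle with Chern class $[\om]$, with $q$ in place of $v$, and gives operators $\iota_\om$ and $B_\om$. Expanding the chain map identities in $\zeta$, we see that $\iota_c$ and $\iota_\om$ commute with $d$, and that
\begin{equation}\label{Cartan}
[\Delta,\iota_c]+[d,B_c]=G\circ(v\partial_vd),\qquad
[\Delta,\iota_\om]+[d,B_\om]=G\circ(q\partial_qd).
\end{equation}
On the right, the derivations are applied to the matrix entries of $d$.

\subsection{Continuation in the flux}

\begin{defn}\label{Standard}
A datum $\dd$ is \emph{standard} if, after extending scalars to the fraction field of $R_I$,
\begin{enumerate}
\item $\Delta$ induces zero on $H^*(C)$, and
\item every class in $H^2(C)$ lifts to a class in $H^2(\mathbf C)$ annihilated by $\kappa$.
\end{enumerate}
\end{defn}

These are conditions on linear maps between finite-dimensional vector spaces. They can therefore be tested over any field containing $R_I$.

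\begin{prop}\label{AllStandard}
Every Floer datum is standard.
\end{prop}

\begin{proof}
We first show that if $\dd'$ has flux $\lambda'\in I$, then $\dd'$ is standard if and only if $\dd$ is. Choose forms $\lambda(s)\alpha+dH_{s,t}$ interpolating between $\dd'$ for $s\ll0$ and $\dd$ for $s\gg0$. They define a continuation map $\Phi_0$. Lemma~\ref{Estimate} applies to this map, to a continuation map in the opposite direction, and to the usual homotopies between their composites and the identity. Hence $\Phi_0$ is a homotopy equivalence over $R_{\lambda'}$.

Next, choose a family of interpolations indexed by $(\tau,r)\in S^1\times\R$ as follows. For $r\ll0$, it consists of the rotation datum of $\dd'$ centered at $s=r$, followed by the interpolation above rotated by $\tau$. For $r\gg0$, it consists of the unrotated interpolation followed by the rotation datum of $\dd$ centered at $s=r$. Lemma~\ref{Estimate} applies again, and the isolated solutions define a map $\Phi_1$. The boundaries of the one-dimensional spaces show that $\Phi=\Phi_0+\zeta\Phi_1$ is a map of equivariant complexes. It is a quasi-isomorphism because $\Phi_0$ is one. The angle $\theta$ is defined and additive on all these spaces. Integrating $d\theta$ over the one-dimensional ones gives an operator which, by the boundaries of the two-dimensional ones, is a homotopy between $\kappa'\Phi$ and $\Phi\kappa$. Testing Definition~\ref{Standard} over the fraction field of $R_{\lambda'}$ proves our assertion.

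Since $\R$ is connected, it remains to treat a datum of flux zero. Let $C_M^*$ be a Morse complex of $M$ with coefficients in $R_0$, twisted by the variable $z$. Repeat the construction above with the zero Hamiltonian at the positive end. The cylinders now close up at $s=+\infty$, and we attach to them a half-infinite gradient line. The map $\Phi_0:C_M^*[v^{\pm1}]\to C^*$ is then the Piunikhin--Salamon--Schwarz equivalence~\cite{PSS}. For $r\geq r_0$ the family defining $\Phi_1$ does not depend on $(\tau,r)$, and we truncate it at $r=r_0$. This creates a new boundary face, the product of $S^1$ with a moduli space for $\Phi_0$. This face has no isolated points. If the input has no factor of $v$, then $\theta$ is constant along the $S^1$ factor, so the face does not contribute to the integrals of $d\theta$ either.

It follows that $\Phi:C_M^*\to\mathbf C$ is a chain map, and that $\kappa\Phi$ is homotopic to $\Phi\iota$, where $\iota$ is the operator of degree $2$ on $C_M^*$ defined by holonomy along gradient lines. The first fact gives condition (1), since $\Delta$ commutes with $v$. Over the fraction field, the local system is nontrivial, so $C_M^*$ has no cohomology in degrees $0$ and $4$. Thus every class in $H^2(C)$ is $\Phi_0(b)$ for some $b\in H^2(C_M)$, and its lift $\Phi(b)$ satisfies $\kappa\Phi(b)=\Phi(\iota b)=0$. This is condition (2).
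\end{proof}

\subsection{The complex at the flux of the loop}

Now let $\dd$ be a datum of flux $1$. Put $\Lambda=\R((q))$, $\Oo=\Lambda[[\eps]]$ and $\F=\Lambda((\eps))$. The substitution
\[
z=q\,e^{\eps}
\]
embeds $R_1$ in $\Oo$. The derivation $q\partial_q$ of $R_1$, taken at fixed $z$, extends to the derivation $\delta=q\partial_q-\partial_\eps$ of $\Oo$. From now on, $C$ has coefficients in $\Oo$. Setting $v=1$, we may also view it as a $\Z/2$-graded complex. Let $C_M^*$ now be the Morse complex with coefficients in $\Oo$, twisted by $e^{\eps}$ in place of $z$. It computes the cohomology of one of the local systems $\Oo_\pm=\R[[\eps]]_\pm\otimes\Oo$.

\begin{lemma}\label{AtTheLoop}
There is a homotopy equivalence $f:C\to C_M$ of $\Z/2$-graded complexes over $\Oo$ under which $\iota_c$ and $\iota_\om$ correspond, up to sign and homotopy, to the cup products with $c_1$ and $[\om]$.
\end{lemma}

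\begin{proof}
We use the action of loops on Floer complexes, as in~\cite{Se:Pi1,On}. If $\psi_t$ is the isotopy of $\dd$, then $\phi_t^{-1}\psi_t$ is Hamiltonian. The transformation $u\mapsto u'=\phi_t^{-1}(u)$ preserves contractibility of loops. It identifies $\Mm$ with the space of Floer trajectories of this Hamiltonian isotopy for the structures $\phi_t^*J$, and it preserves the energy and the line $u(\cdot,0)$. By~\eqref{Energy}, after multiplying the generators by suitable powers of $q$, we have $\om(u')=\om(u)+a(u)$. So the weight of $u$ is $q^{\om(u')}e^{\eps a(u')}$. In other words, $C$ is a Hamiltonian Floer complex twisted by a local system on $M$.

In dimension four, the Piunikhin--Salamon--Schwarz equivalence is defined for any loop of compatible structures~\cite{PSS,Se:Pi1,MS:Book}, and local coefficients are carried along the line $t=0$. It takes the cap product to the quantum product. The latter is the cup product, since $J$ has no spheres.

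It remains to compare our operators with cap products. The function $\theta(u)-\theta_u(0)$ has a continuous real lift which is additive under breaking. Choose a generic section of $L$, with zero set $D$. As long as $u(\cdot,0)$ misses $D$, integrating the connection form in the trivialization given by this section provides an additive real lift of $\theta_u(0)$, up to constants attached to the two ends. This lift jumps by $\pm1$ when the line crosses $D$. Hence the integral of $d\theta$ over a one-dimensional moduli space is the signed number of trajectories whose line meets $D$, plus boundary terms. The first number defines the cap product with $D$, and the boundary terms form a null-homotopic map.
\end{proof}

We choose the Morse function so that $C_M^0$ has a single generator $1$. Then
\begin{equation}\label{Unit}
d1=\eps\,e ,
\end{equation}
where the reduction of $e\in C_M^1$ modulo $\eps$ represents $\pm a$. We use $f$ to identify the cohomology of $C/\eps C$ with $H^*(M;\Lambda)$. The operator $\Delta$ acts on this space and reverses parity. We do not claim that it respects the usual grading.

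\begin{lemma}\label{DeltaOmega}
For every real number $k$, the component of $\Delta([\om]-kc_1)$ in $H^1(M;\Lambda)$ is $\pm a$.
\end{lemma}

\begin{proof}
Applying a homotopy inverse of $f$ to~\eqref{Unit}, we get cochains $p,e'\in C$ with $dp=\eps e'$, whose reductions represent $1$ and $\pm a$. Since $\delta\eps=-1$ and $v\partial_v\eps=0$, we have, modulo $\eps$,
\[
(\delta d)\,p=\delta(\eps e')-d(\delta p)\equiv-e'-d(\delta p),\qquad
(v\partial_vd)\,p\equiv-d(v\partial_vp).
\]
Now apply~\eqref{Cartan} to $p$, and recall that $G$ is homotopic to $\pm\mathrm{id}$. In $H^*(M;\Lambda)$ this gives
\[
\Delta[\om]=[\om]\cup\Delta1\pm a,\qquad\Delta c_1=c_1\cup\Delta1 .
\]
The class $\Delta1$ is odd, so both cup products lie in $H^3(M;\Lambda)$.
\end{proof}

\subsection{Proof of Proposition~\ref{Main}}

We may assume that the loop is normalized. Suppose that $c_1^2\neq0$, and choose $k$ so that $\beta=[\om]-kc_1$ satisfies $\beta\cdot c_1=0$. By Proposition~\ref{Lifts} and Lemma~\ref{AtTheLoop}, there is a cocycle $b\in C^2$ such that $fb$ represents a class in $H^2(C_M)$ reducing to $\beta$. By Poincar\'e duality, $H^4(C_M)=\Oo/\eps$, so a class of degree four vanishes if its reduction does. Hence $c_1\cup fb$ is exact, and
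\[
\iota_cb=dy\qquad\text{for some }y\in C^3 .
\]
The point is that $y$ has coefficients in $\Oo$, with no pole at $\eps=0$.

By Proposition~\ref{AllStandard}, the datum is standard over $\F$. Condition (2) gives a cochain $b'\in C^0\otimes\F$ with $db'=-\Delta b$, and cochains $y',y''$ over $\F$, such that $\kappa(b+\zeta b')=\mathbf d(y'+\zeta y'')$. This means that
\[
dy'=\iota_cb,\qquad\iota_cb'+(B_c+G\,v\partial_v)\,b=\Delta y'+dy'' .
\]
The difference $y'-y$ is a cocycle, so $\Delta(y'-y)$ is exact over $\F$ by condition (1). Therefore $\iota_cb'\in C+d(C\otimes\F)$. By Lemma~\ref{AtTheLoop}, we have $f\iota_c=\pm c_1\cup f+dT+Td$ for an operator $T$ defined over $\Oo$. As $db'$ belongs to $C$, we conclude that
\begin{equation}\label{NoPole}
c_1\cup fb'\in C_M+d(C_M\otimes\F).
\end{equation}

We now use the integer grading of $C_M$. Let $g\cdot1$, with $g\in\F$, be the component of $fb'$ of degree zero. By~\eqref{Unit}, the component of degree one of the equation $d(fb')=-f\Delta b$ reads
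\[
g\,\eps\,e=-(f\Delta b)_1 .
\]
The right hand side has coefficients in $\Oo$, and it is nonzero modulo $\eps$ by Lemma~\ref{DeltaOmega}. The same is true of $e$. Hence $g\eps$ is a unit of $\Oo$, that is, $g$ has a simple pole. Taking the component of degree two of~\eqref{NoPole} and dividing by $g$, we obtain
\[
c_1\cup1\in\eps\,C_M^2+d(C_M^1\otimes\F).
\]
Thus $c_1$ is the reduction of a class in $H^2(C_M)$ which vanishes over $\F$, that is, of a torsion class.

On the other hand, Proposition~\ref{Lifts} shows that $c_1$ is also the reduction of a class with coefficients in the dual local system. The Poincar\'e pairing
\[
H^2(M;\Oo_+)\times H^2(M;\Oo_-)\to\Oo
\]
vanishes on torsion classes and reduces modulo $\eps$ to the intersection form. Pairing the two lifts gives $c_1^2=0$, contrary to our assumption.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
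\section{Vanishing of the flux}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section, we deduce the two theorems of the Introduction. We first recall why the orbits cause no difficulty in the case of general type.

\begin{lemma}\label{Orbits}
If a closed symplectic $4$-manifold has $c_1^2\neq0$, then the orbits of any loop of diffeomorphisms have finite order in $\pi_1(M)$.
\end{lemma}

\begin{proof}
The loop lifts to an equivariant isotopy of the universal cover, from the identity to the deck transformation $g$ given by an orbit. Hence $g$ acts trivially on reduced $L^2$-cohomology, and it fixes every $L^2$ harmonic form. If $g$ has infinite order, such a form must vanish. Atiyah's $L^2$-index theorem~\cite{Ati} then gives $\chi=\sigma=0$, so that $c_1^2=2\chi+3\sigma=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{GeneralType}]
Suppose that some loop has nonzero flux. By Proposition~\ref{BlowDown}, we may assume that $M$ is minimal, so that $c_1^2>0$. By Lemma~\ref{Orbits}, an iterate of the loop has contractible orbits. Its flux is still nonzero, which contradicts Proposition~\ref{Main}.
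\end{proof}

\begin{proof}[Proof of Theorem~\ref{Contractible}]
Let $\phi$ be a loop with contractible orbits and flux $a$. In Kodaira dimension two, Theorem~\ref{GeneralType} gives $a=0$.

If $M$ is rational or ruled, multiplication by $[\om]$ is injective on $H^1(M)$. Indeed, this group is either zero or pulled back from the base of a ruling, whose fibers have nonzero area. Since $a\cup[\om]$ is Poincar\'e dual to a multiple of the class of an orbit~\cite{LMP1}, we again get $a=0$.

Suppose finally that the Kodaira dimension is zero and that $a\neq0$. By Proposition~\ref{BlowDown}, we may assume that the triple is normalized, so that $c_1$ is torsion. Bauer~\cite{Ba} and Li~\cite{Li} proved that a closed symplectic $4$-manifold with torsion $c_1$ has $b_1\leq4$, and has $\chi=0$ if $b_1>0$. If $H^1(M;\R[[\eps]]_+)$ has rank $r$, then the $n$-fold cyclic cover determined by the primitive class on the ray of $a$ has $b_1\geq nr$. These covers have torsion $c_1$, so $r=0$. By duality the rank in degree three is zero as well, and so are the ranks in degrees zero and four. Because $\chi=0$, the module $H^2(M;\R[[\eps]]_+)$ is torsion. Pairing the two lifts of $[\om]$ given by Proposition~\ref{Lifts}, we find that $[\om]^2=0$, which is impossible.
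\end{proof}

\begin{thebibliography}{99}

\bibitem{At} M.~S. Atallah, \emph{Remarks on symplectic circle actions, torsion and loops}, Algebr. Geom. Topol. \textbf{24} (2024), 2367--2384.

\bibitem{Ati} M.~F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque \textbf{32--33} (1976), 43--72.

\bibitem{BC} J.-F. Barraud and O. Cornea, \emph{Lagrangian intersections and the Serre spectral sequence}, Ann. of Math. \textbf{166} (2007), 657--722.

\bibitem{Ba} S. Bauer, \emph{Almost complex $4$-manifolds with vanishing first Chern class}, J. Differential Geom. \textbf{79} (2008), 25--32.

\bibitem{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. \textbf{80} (1995), 251--292.

\bibitem{Gi} A. Givental, \emph{Homological geometry I. Projective hypersurfaces}, Selecta Math. \textbf{1} (1995), 325--345.

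\bibitem{Go} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995), 527--595.

\bibitem{KKM} J. K\k{e}dra, D. Kotschick and S. Morita, \emph{Crossed flux homomorphisms and vanishing theorems for flux groups}, Geom. Funct. Anal. \textbf{16} (2006), 1246--1273.

\bibitem{LMP1} F. Lalonde, D. McDuff and L. Polterovich, \emph{On the flux conjectures}, CRM Proc. Lecture Notes \textbf{15}, Amer. Math. Soc., 1998, 69--85.

\bibitem{LMP2} F. Lalonde, D. McDuff and L. Polterovich, \emph{Topological rigidity of Hamiltonian loops and quantum homology}, Invent. Math. \textbf{135} (1999), 369--385.

\bibitem{LP} F. Lalonde and M. Pinsonnault, \emph{The topology of the space of symplectic balls in rational $4$-manifolds}, Duke Math. J. \textbf{122} (2004), 347--397.

\bibitem{LO} H.~V. L\^e and K. Ono, \emph{Symplectic fixed points, the Calabi invariant and Novikov homology}, Topology \textbf{34} (1995), 155--176.

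\bibitem{Li} T.-J. Li, \emph{Quaternionic bundles and Betti numbers of symplectic $4$-manifolds with Kodaira dimension zero}, Int. Math. Res. Not. (2006), Art. ID 37385.

\bibitem{Liu} A.-K. Liu, \emph{Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett. \textbf{3} (1996), 569--585.

\bibitem{MD:Flux} D. McDuff, \emph{Symplectic diffeomorphisms and the flux homomorphism}, Invent. Math. \textbf{77} (1984), 353--366.

\bibitem{MD:Moment} D. McDuff, \emph{The moment map for circle actions on symplectic manifolds}, J. Geom. Phys. \textbf{5} (1988), 149--160.

\bibitem{MD:Fibrations} D. McDuff, \emph{Quantum homology of fibrations over $S^2$}, Internat. J. Math. \textbf{11} (2000), 665--721; numbering as in arXiv:math/9905092.

\bibitem{MS:Survey} D. McDuff and D. Salamon, \emph{A survey of symplectic $4$-manifolds with $b^+=1$}, Turkish J. Math. \textbf{20} (1996), 47--60.

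\bibitem{MS:Book} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{On} K. Ono, \emph{Floer--Novikov cohomology and the flux conjecture}, Geom. Funct. Anal. \textbf{16} (2006), 981--1020.

\bibitem{Pi} M. Pinsonnault, \emph{Maximal compact tori in the Hamiltonian group of $4$-dimensional symplectic manifolds}, J. Mod. Dyn. \textbf{2} (2008), 431--455.

\bibitem{PSS} S. Piunikhin, D. Salamon and M. Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, in: Contact and symplectic geometry, Cambridge Univ. Press, 1996, 171--200.

\bibitem{Se:Pi1} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. \textbf{7} (1997), 1046--1095.

\bibitem{Se:Connections} P. Seidel, \emph{Connections on equivariant Hamiltonian Floer cohomology}, Comment. Math. Helv. \textbf{93} (2018), 587--644.

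\bibitem{Ta} C.~H. Taubes, \emph{$SW\Rightarrow Gr$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. \textbf{9} (1996), 845--918.

\bibitem{To} S. Tolman, \emph{Non-Hamiltonian actions with isolated fixed points}, Invent. Math. \textbf{210} (2017), 877--910.

\end{thebibliography}

\end{document}
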